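\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\lessapprox}

\begin{document}
\title[No absolutely continuous spectrum at any coupling]{Schr\"odinger
operators with almost Coulomb decay and no absolutely continuous
spectrum at any nonzero coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 2$ and $\gamma<1$, we construct one smooth potential
with $|V(x)|\leq\langle x\rangle^{-\gamma}$ such that $-\Delta+tV$ has
no absolutely continuous spectrum for any real $t\neq0$. In the plane,
the spectral measures are zero-dimensional for all $t\neq 0$ and pure
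point for almost all $t$. Thus Simon's $L^2$--conjecture fails even
for generic coupling, and Denisov's generic result, obtained from
hyperbolic pencils, is sharp on the power scale.
\end{abstract}
\maketitle

\section{Introduction}

We study the family of Schr\"odinger operators
\begin{equation}
H(t)=-\Delta+tV(x),\qquad x\in\mathbb R^d,\quad d\geq2,\quad t\in\mathbb R,
\end{equation}
where $V$ is real and bounded, so that $H(t)$ is self-adjoint on
$H^2(\mathbb R^d)$. A property holds for \emph{generic} $t$ if it holds
for Lebesgue almost every $t$.

How slowly can $V$ decay without destroying the a.c. spectrum? For
$d=1$, square summability is enough \cite{dk}. Simon \cite{simon}
conjectured that the same is true for $d\geq 2$ if
\begin{equation}
\int_{\mathbb R^d}V^2(x)\langle x\rangle^{1-d+\sigma}dx<\infty
\label{l2}
\end{equation}
with $\sigma=0$. Denisov \cite{den} approached the problem by letting
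the coupling vary. Using hyperbolic pencils, he proved that the a.c.
spectrum covers $\mathbb R^+$ for generic $t$ in the one-dimensional
model with an operator-valued $L^2$ potential. He obtained the same
conclusion for $H(t)$ in $\mathbb R^3$ when
\begin{equation}
\int_1^\infty r\,v^2(r)\,dr<\infty,\qquad v(r)=\sup_{|x|=r}|V(x)|.
\label{den}
\end{equation}
Safronov \cite{saf} reached the $L^2$ scale for generic $t$ under an
additional condition on angular derivatives. The survey \cite{survey}
singles out the class $|V|\leq C\langle x\rangle^{-\gamma}$ with
$\gamma$ just below $1$, and asks how the a.c. spectrum depends on
$t\neq0$. Recently, Becker and Yang \cite{by} disproved Simon's
conjecture: for $\sigma<1/3$, they found a bounded $V$ satisfying
(\ref{l2}) such that $H(1)$ has pure point spectrum. Their theorem
concerns one value of the coupling and gives no pointwise decay.

We show that varying the coupling does not help. For each $\gamma<1$, a
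single potential of size $\langle x\rangle^{-\gamma}$ removes the a.c.
spectrum for \emph{all} $t\neq0$ (Theorems \ref{plane} and
\ref{space}). In the plane, it produces localization for generic $t$.
These potentials satisfy (\ref{l2}) for $\sigma<2\gamma-1$. The range of
$\gamma$ is optimal up to the endpoint, since $\gamma>1$ is the
short-range case. It also follows that the weight $r$ in (\ref{den})
cannot be replaced by $r^\sigma$ with $\sigma<1$.

Two of our ingredients appear in \cite{by}. One is the collection of an
outgoing wave into narrow channels by a slowly growing periodic lens.
The other is the passage from compactly supported approximate solutions
to point spectrum by spectral averaging. In \cite{by} the channels end
in barriers. We use no barriers. Instead, each channel is deformed into
a very weak Bragg waveguide (cf.~\cite{yy}) which closes as a wedge, and
the wave is turned back by the centrifugal force at the tip. This works
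simultaneously for all energies in a given compact set and for an
interval of couplings. The guided mode is a state in a spectral gap, of
the kind studied in \cite{flw}. We produce it by the device of von
Neumann and Wigner \cite{nw}: the eigenfunction is chosen first and the
potential is computed from it.

The paper is organized as follows. In the second section, we build the
reflecting potential and treat $d=2$. The third section deals with
$d\geq3$. The appendix proves the adiabatic lemma used in the
construction.

We write $\langle x\rangle=(1+|x|^2)^{1/2}$, and $\|\cdot\|$ is the $L^2$
norm. We fix a smooth nondecreasing $\eta$ with $\eta=0$ on
$(-\infty,0]$ and $\eta=1$ on $[1/2,\infty)$. We also fix an even
$\chi\in C_c^\infty(-1,1)$ with $0\leq \chi\leq1$ and $\chi=1$ on
$[-1/2,1/2]$. The density of the a.c. part of the spectral measure of
$f$ is denoted by $\sigma_f'$.

\section{Two-dimensional Schr\"odinger operators and reflecting
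potentials}

This section is devoted to the following result.

\begin{theorem}\label{plane}
For every $\gamma\in(0,1)$, there is a real $V\in C^\infty(\mathbb R^2)$
with $|V(x)|\leq\langle x\rangle^{-\gamma}$ and the following properties.
\begin{itemize}
\item[(a)] For every $t\neq0$, the spectral measure of $H(t)$ is carried
by a set of Hausdorff dimension zero. In particular,
$\sigma_{ac}(H(t))=\emptyset$.
\item[(b)] For generic $t$, $H(t)$ has an orthonormal basis of
eigenfunctions. Every eigenfunction $\psi$ with a positive eigenvalue
satisfies $\langle x\rangle^n\psi\in L^2$ for all $n$.
\end{itemize}
\end{theorem}

The potential will be a sum of compactly supported mirrors $W_R$. Fix
$\delta\in(0,1/10]$ with $3\delta\leq1-\gamma$. For large $R$, put
\[
\Lambda=R^\delta,\quad \beta=(\Lambda/R)^{1/2},\quad D=R^{1/\delta},\quad
\nu=\beta D,\quad L=\ln^2R,\quad N=[\beta R/L^2].
\]
The mirror consists of $N$ waveguides, which start at distance $2R$ from
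the origin and end at distance about $D$.

Below, $k$ ranges over a fixed compact set $K\subset(0,\infty)$ and
$\ell$ over the integers with $|\ell|\leq R^{1/4}$. We write $X\la Y$ if
$|X|\leq CL^CY$. The constants may depend on $\delta$, $K$, the number
of derivatives, and the order of accuracy $M$. They do not depend on
$R$, $k$, $\ell$, or on $t$ in the range $|t-1|\leq c_0$ fixed in Lemma
\ref{line}. Notice that $e^{-cL}$ is smaller than every power of $1/R$.

We begin with the cross-section of a waveguide. Let $m$ be a smooth odd
function, concave on $[0,\infty)$ and equal to $1$ on $[1,\infty)$. Call
a triple $(a,\lambda,\kappa)$ \emph{admissible} if
\[
a\geq0,\ |\lambda|\leq1,\ \kappa=1\qquad\text{or}\qquad
a=0,\ \lambda=1,\ 0<\kappa\leq1.
\]
For such a triple, set
\[
\vartheta(y)=\int_0^y\eta(\langle x\rangle-a)\,dx,\qquad
w(y)=\kappa\int_0^ym\cos^2\vartheta\,dx,\qquad
\phi_*=e^{-w}\cos\vartheta .
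\]
Differentiation gives $-\phi_*''+q\phi_*=\lambda\phi_*$, where
\[
q=\lambda-\vartheta'^2-\vartheta''\tan\vartheta
+2\kappa m\vartheta'\sin2\vartheta-\kappa m'\cos^2\vartheta
+\kappa^2m^2\cos^4\vartheta .
\]
The set $\{y>0:a<\langle y\rangle<a+1/2\}$ has length at most
$\sqrt5/2$. Hence $|\vartheta|\leq\sqrt5/2<\pi/2$ on the support of
$\vartheta''$, and $q$ is smooth. For $\kappa=1$, all its derivatives in
$y,a,\lambda$ are uniformly bounded. For $a=0$, $\lambda=1$, we have
$\vartheta=y$, so $(\kappa\partial_\kappa)^i\partial_y^jq=O(\kappa)$ for
all $i,j\geq0$. Finally, if $\lambda=-1$ and $\kappa=1$, then
\begin{equation}
q(y)=q_0(y):=m^2-m'-1\qquad\text{for }\langle y\rangle\leq a.
\label{well}
\end{equation}
The well $q_0$ is even, nondecreasing on $[0,\infty)$, and supported in
$[-1,1]$.

\begin{lemma}\label{line}
There are $c_0,c_1,c_2\in(0,1)$ with the following property. For every
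admissible triple and $|t-1|\leq c_0$, the operator
$T=-\partial_y^2+tq$ on $L^2(\mathbb R)$ has a simple eigenvalue $\mu$
with $|\mu-\lambda|\leq c_1\kappa/4$, at distance at least $c_1\kappa$
from the rest of the spectrum. Its real normalized eigenfunction $\phi$
is even. With $\omega=c_2\kappa$,
\begin{equation}
\|e^{\omega\langle y\rangle}v\|\leq
C\kappa^{-1}\|e^{\omega\langle y\rangle}(T-\mu)v\|+C|\langle v,\phi\rangle|,
\qquad v\in H^2(\mathbb R).
\label{ct}
\end{equation}
\end{lemma}

\begin{proof}
Take $t=1$ first. From the definition,
\begin{equation}
w(y)-w(x)\geq\kappa(y-x)/2-C,\qquad 0\leq x\leq y.
\label{growth}
\end{equation}
Let $\psi_*$ solve the same equation as $\phi_*$, with $\psi_*(0)=0$ and
$\psi_*'(0)=1$. We claim that $|\psi_*|\leq Ce^w$. Define $y_1$ by
$\vartheta(y_1)=1.2$. On $[0,y_1]$,
\[
0\leq \psi_*=\phi_*\int_0^y\phi_*^{-2}dx\leq Ce^{-w}\int_0^ye^{2w}dx\leq Ce^w,
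\]
because either $\kappa=1$ or $y_1=1.2$. For $y\geq y_1$, we have
$\vartheta'=1$ and
\[
\psi_*=e^w\sin\vartheta+\phi_*\Bigl(c-\int_{y_1}^y\kappa m\,
e^{2w}\sin2\vartheta\,dx\Bigr),\qquad |c|\leq Ce^{2w(y_1)},
\]
since the Wronskian of $\phi_*$ and the right-hand side equals $1$. Now
(\ref{growth}) gives the claim.

Given $g\perp\phi_*$, put
$v(y)=\phi_*(y)\int_0^y\psi_*g+\psi_*(y)\int_y^\infty\phi_*g$ for $y>0$,
and use the reflected formula for $y<0$. The kernel is bounded by
$Ce^{-\kappa|x-y|/2}$, so $\|v\|\leq C\kappa^{-1}\|g\|$. Also
$v(\pm0)=0$, and the jump of $v'$ at zero is $\int\phi_*g=0$. Thus
$(T-\lambda)v=g$. Consequently, the simple eigenvalue $\lambda$ lies at
distance at least $2c_1\kappa$ from the rest of the spectrum, for some
absolute $c_1\in(0,1)$.

Since $\|q\|_\infty\leq C\kappa$, we can choose $c_0$ so that
$c_0\|q\|_\infty\leq c_1\kappa/4$. Perturbation theory gives the
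assertions about $\mu$ and the bound
$\|\phi-\phi_*/\|\phi_*\|\|\leq Cc_0$. For small $c_0$, this forces
$\phi$ to be even.

For (\ref{ct}), we use the Combes--Thomas argument. We have
$\|\phi_*\|^2\geq\kappa^{-1}\int_0^\infty e^{-2w}w'=(2\kappa)^{-1}$ and
$\|\langle y\rangle\phi_*\|^2\leq C\kappa^{-3}$. Therefore
$\|(1-e^{-\omega\langle y\rangle})\phi\|\leq C(c_0+c_2)$. Let
$\xi=\omega\langle y\rangle/(1+\epsilon\langle y\rangle)$ and
$\tilde v=e^\xi v$. Since $|\xi'|+|\xi''|\leq C\omega$ and
$\|\tilde v'\|\leq C\|(T-\mu)\tilde v\|+C\|\tilde v\|$, for small $c_2$
we get
\[
\|(T-\mu)\tilde v\|\leq2\|e^\xi(T-\mu)v\|+Cc_2\kappa\|\tilde v\|.
\]
The spectral gap gives
\[
\|\tilde v\|\leq(c_1\kappa)^{-1}\|(T-\mu)\tilde v\|+|\langle v,\phi\rangle|
+\|(1-e^{-\xi})\phi\|\,\|\tilde v\|.
\]
For small $c_0$ and $c_2$, the terms with $\|\tilde v\|$ on the right
are absorbed. Now let $\epsilon\to0$.
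\end{proof}

\begin{lemma}\label{circle}
Consider $-\partial_y^2+tq_0$, $t\geq0$, on $[-l,l]$, $l\geq2$, with
periodic boundary conditions. Its lowest eigenvalue lies at distance at
least $l^{-2}$ from the next one. If $|t-1|\leq c_0$ and
$L\leq l\leq L^3$, the lowest eigenvalue equals $\mu_*+O(e^{-cL})$, where
$\mu_*$ is the eigenvalue from Lemma \ref{line} for the triple
$(2L,-1,1)$.
\end{lemma}

\begin{proof}
The normalized positive ground state $\phi$ is even, and
$\phi'(0)=\phi'(l)=0$. Since $q_0$ is monotone on $[0,l]$, $\phi''$ can
change sign there only from minus to plus. Hence $\phi$ is nonincreasing
on $[0,l]$. By Cauchy--Schwarz,
$\int\phi^2|f-f(0)|^2\leq l^2\int\phi^2|f'|^2$ for every $f$. The ground
state representation now gives the gap.

Let $\mu_0$ be the lowest eigenvalue of $-\partial_y^2+tq_0$ on the line.
It equals $-1$ for $t=1$, so $|\mu_0+1|\leq c_1/4$. Its positive
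eigenfunction decays exponentially. Multiplied by $\chi(y/L)$, it solves
both the periodic equation and the equation of Lemma \ref{line} at
energy $\mu_0$, with error $O(e^{-cL})$; see (\ref{well}). Lemma
\ref{line} then gives $\mu_*=\mu_0+O(e^{-cL})$. On the circle, pair this
nonnegative approximate solution with $\phi$. We have
$\phi(0)\geq(2l)^{-1/2}$ and $|\phi''|\leq C\phi(0)$, so their inner
product is at least $cl^{-1/2}$. Thus the lowest periodic eigenvalue is
also $\mu_0+O(e^{-cL})$.
\end{proof}

Now we define the mirror. Let $(r,\theta)$ be the polar coordinates,
$\theta_j=2\pi j/N$, and $\Sigma_j=\{|\theta-\theta_j|\leq\pi/N\}$. In
$\Sigma_0$, we also use polar coordinates centered at $(D,0)$:
\[
x=(D-\rho\cos\varphi,\ \rho\sin\varphi),\qquad s=D-\rho,\qquad
y=\nu\varphi,\qquad b(s)=\nu/\rho .
\]
In these coordinates,
\begin{equation}
-\rho^{1/2}\Delta\rho^{-1/2}=-\partial_s^2-b^2\partial_y^2-(2\rho)^{-2}.
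\label{wedge}
\end{equation}
Put
\[
\tau(s)=\eta(s/R-2),\qquad a(s)=2L(1-\eta(s/R-6)),\qquad
\lambda(s)=2\eta(s/R-6)-1.
\]
Choose a smooth $\kappa(s)\leq1$, equal to $1$ for $s\leq7R$ and constant
for $s\geq D/2$, such that $\kappa(s)\asymp R/s$ on $[R,D]$ and
$|(s\partial_s)^i\kappa|\leq C_i\kappa$. The triple
$(a(s),\lambda(s),\kappa(s))$ is admissible. Its potential $q(s,y)$
satisfies $(s\partial_s)^i\partial_y^jq\la\kappa(s)$. In $\Sigma_0$,
define
\begin{equation}
W_R=\tau(s)\,\eta(L\rho/\nu-1)\,\chi(\kappa(s)y/L)\,b^2(s)\,q(s,y).
\label{mirror}
\end{equation}
Carry $W_R$ and the coordinates $s,y,\rho$ to the other sectors by
rotation. The set $\{s\geq2R,\ |y|\leq L/\kappa(s)\}$ in $\Sigma_j$ is
called the $j$-th \emph{guide}.

In the region $R/2\leq r\leq6R$ of $\Sigma_0$, we use the variable
$z=\beta R\theta$. Thus $|z|\leq l_0:=\pi\beta R/N\asymp L^2$. In this
region, $F=O^*(\epsilon)$ means that
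$(r\partial_r)^i\partial_z^jF\la\epsilon$ for all $i,j\geq 0$.

\begin{lemma}\label{geometry}
For large $R$, the $j$-th guide lies in $|\theta-\theta_j|\leq\pi/(2N)$,
and $s\leq r\leq2s$ on it. The function $W_R$ is smooth, even in $x_2$,
supported in $2R\leq r\leq2D$, and $|W_R|\leq r^{2\delta-1}$. For
$R/2\leq r\leq6R$,
\begin{equation}
s=r+O^*(1),\quad y=rz/R+O^*(R^{-1}),\quad
W_R=\beta^2\tau(r)q_0(rz/R)+O^*(\beta^2/R).
\label{change}
\end{equation}
\end{lemma}

\begin{proof}
We always have $s\leq r$. On the guide, the distance from $x$ to $(s,0)$
is at most $\rho|\varphi|\leq|y|/\beta\leq CLs/(\beta R)$. This proves
the first assertion, and smoothness follows. For $s\leq D/2$, we have
$b^2\kappa\leq C\Lambda/s\leq Cs^{\delta-1}$. For $s\geq D/2$ and
$\rho\geq\nu/L$, we have $b^2\kappa\leq CL^2R/D=CL^2D^{\delta-1}$. This
gives the bound on $W_R$.

For (\ref{change}), notice that $\theta=O^*((\Lambda R)^{-1/2})$,
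$\rho=D(1+O^*(R/D))$, and
\[
r-s=\frac{2Dr(1-\cos\theta)}{\rho+D-r},\qquad
y=\nu\arcsin\frac{r\sin\theta}{\rho}.
\]
Also $W_R=\tau(s)b^2q_0(y)$ for $s\leq6R$, by (\ref{well}).
\end{proof}

We will propagate waves through $W_R$ with the help of an adiabatic
lemma, whose setting is as follows. The variable $s$ runs over
$[s_-,s_+]\subset[R/2,D]$, and $y$ over the line or a circle. We are
given functions $\kappa(s)\in[cR/s,1]$ and $\omega(s)\in[0,1]$, with
$\omega=0$ in the case of the circle. A family of smooth functions
$\Psi(s,y)$, depending on $R,k,t,\ell$, belongs to $\cS$ if
\[
\sup_s\|e^{\omega(s)\langle y\rangle}(s\partial_s)^i\partial_y^j
\Psi(s,\cdot)\|\la1,\qquad i,j\geq0 .
\]
Let $T(s)=-\partial_y^2+Q(s,y)$, with $Q$ real, have a bounded, isolated,
simple eigenvalue $\mu(s)$ with real normalized eigenfunction $\phi(s)$,
both smooth in $s$. Consider
\[
\mathcal L=-\partial_s^2+b^2(s)T(s)-k^2+\cE,
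\]
where $\cE$ is a differential operator in $y$. We assume:
\begin{itemize}
\item[(A1)] $b\asymp\beta$, $(s\partial_s)^ib\la\beta$, and
$(s\partial_s)^i\partial_y^jQ\la\kappa$ for all $i,j\geq0$;
\item[(A2)] inequality (\ref{ct}) holds for each $s$, with $C$ replaced
by $CL^C$;
\item[(A3)] $\cE$ maps $\cS$ into $(\Lambda s)^{-1}\cS$.
\end{itemize}
Put $p=(k^2-b^2\mu)^{1/2}$, and let $\Theta$ be a primitive of $p$.

\begin{lemma}\label{adiabatic}
We have $\phi\in\cS$ and $(s\partial_s)^i\mu\la1$. For every $g\in\cS$,
every bounded number $\alpha_+$, and every $M$, there is $\Psi\in\cS$
such that
\[
e^{-i\Theta}\mathcal L(e^{i\Theta}\Psi)-s^{-1}g\in R^{-M}\cS,\qquad
\langle\Psi(s_+),\phi(s_+)\rangle=\alpha_+ .
\]
It has the following additional properties.
\begin{itemize}
\item[(i)] If $\alpha_+=0$ and $g=0$ for $s\geq s_*$, then $\Psi=0$ for
$s\geq s_*$.
\item[(ii)] Suppose that, on some interval, $g=0$, $\phi$ does not depend
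on $s$, and $\cE\phi$ is a multiple of $\phi$. Then $\Psi$ is a multiple
of $\phi$ there.
\item[(iii)] If $Q,\phi,g$ are even in $y$ and $\cE$ preserves parity,
then $\Psi$ is even.
\end{itemize}
\end{lemma}

The proof is given in the appendix. The next lemma is the heart of the
paper. It says that $W_R$ reflects every low angular mode into itself.

\begin{lemma}\label{reflect}
Fix $M$ and let $R$ be large. For $k\in K$, $|t-1|\leq c_0$, and
$|\ell|\leq R^{1/4}$, there is a smooth function $U_\ell$ on
$\{r\geq R/2\}$, vanishing for $r\geq2D$, such that:
\begin{itemize}
\item[(a)] $\|(-\Delta+tW_R-k^2)U_\ell\|_{H^1(r>R/2)}\leq R^{-M}$;
\item[(b)] for $R/2\leq r\leq R$, we have
$U_\ell=r^{-1/2}h_\ell(r)e^{i\ell\theta}$, where $h_\ell$ is real,
$h_\ell^2+h_\ell'^2\asymp1$, and
\begin{equation}
-h_\ell''+(\ell^2-1/4)r^{-2}h_\ell=k^2h_\ell;
\label{free}
\end{equation}
\item[(c)] $\|U_\ell\|_{H^1(R/2<r<X)}\la X^{3/4}$ for $X\geq R$;
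\item[(d)] $\partial_r^i\partial_\theta^j(r^{1/2}U_0)\la(\beta R)^j$ for
$r\leq6R$, and $U_0$ is supported in the guides for $r\geq5R$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a term \emph{negligible} if it and any fixed number of its
derivatives are $O(R^{-M'})$, where $M'$ can be made arbitrarily large by
increasing the accuracy in Lemma \ref{adiabatic}. All lengths in the
problem are bounded by powers of $R$, so a negligible error satisfies
(a).

\emph{Step 1: one guide.} Apply Lemma \ref{adiabatic} on
$[3R,3D/4]\times\mathbb R$ with
\[
Q=tq(s,y),\quad \omega=c_2\kappa,\quad \cE=-(2\rho)^{-2},\quad g=0,\quad
\alpha_+=p(s_+)^{-1/2}.
\]
Its assumptions hold by Lemma \ref{line}. Put
\[
G=(\nu/N)^{1/2}\rho^{-1/2}\chi(2\kappa y/L)\,e^{i\Theta(s)}\Psi(s,y).
\]
This function is even in $y$. On its support, all cutoffs in
(\ref{mirror}) equal $1$. Where $\chi(2\kappa y/L)\neq1$, the weight
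$e^{\omega\langle y\rangle}$ exceeds $e^{cL}$. By (\ref{wedge}),
$(-\Delta+tW_R-k^2)G$ is therefore negligible.

For $s\geq D/2$, property (ii) gives $e^{i\Theta}\Psi=\mathsf g(s)\phi(y)$.
Up to a negligible error, $\mathsf g$ solves
\begin{equation}
-\mathsf g''+(\nu^2\mu-1/4)\rho^{-2}\mathsf g=k^2\mathsf g,
\label{bessel}
\end{equation}
where $\mu\in[3/4,5/4]$ is now constant. The choice of $\alpha_+$ gives
\begin{equation}
\Im(\bar{\mathsf g}\mathsf g')=1+o(1)
\label{flux}
\end{equation}
at $s_+$, and hence on all of $[D/2,3D/4]$.

\emph{Step 2: the entrance.} For $R/2\leq r\leq6R$, consider functions
$r^{-1/2}e^{i\ell\theta}u(r,z)$ with $u$ of period $2l_0$ in $z$. By
(\ref{change}), $-\Delta+tW_R-k^2$ acts on $u$ as an operator of the form
$\mathcal L$, in the variables $(r,z)$, with
\begin{gather*}
b_1=\beta R/r,\qquad Q_1=t\tau(r)(r/R)^2q_0(rz/R),\\
\cE_1=r^{-2}(\ell^2-1/4-2i\ell\beta R\,\partial_z)+O^*(\beta^2/R).
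\end{gather*}
Take $\kappa=1$, $\omega=0$, and the lowest eigenvalue $\mu_1(r)$. After
the substitution $y=rz/R$, Lemma \ref{circle} gives (A2). Condition (A3)
holds because $\Lambda^2\leq R^{1/4}$. Let $p_1$ and $\Theta_1$ be the
corresponding momentum and phase.

For $4R\leq r\leq6R$, Lemma \ref{circle} gives
$b_1^2\mu_1=\beta^2(\mu_*+O(e^{-cL}))$. By interpolation with
$(r\partial_r)^i\mu_1\la1$, the derivatives of the remainder are
negligible too. Since $b^2\mu=\beta^2\mu_*(1+O^*(R/D))$, we get
$p(r)-p_1(r)=O^*(R^{-1})$. Together with (\ref{change}), this yields
$e^{i\Theta(s)-i\Theta_1(r)}=O^*(1)$. Moreover,
$\nu r/(N\rho)\asymp L^2$ and $e^{-i\ell\theta}=O^*(1)$.

Let $F_\ell=e^{i\ell\theta_j}G$ in $\Sigma_j$. The preceding estimates
show that
\[
F_\ell=r^{-1/2}e^{i\ell\theta}e^{i\Theta_1(r)}\Psi_1(r,z),\qquad
4R\leq r\leq6R,
\]
with a periodic $\Psi_1=O^*(1)$. The commutator produced by the cutoff
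$\eta(r/R-4)$ therefore equals
$r^{-1/2}e^{i\ell\theta}e^{i\Theta_1}r^{-1}g$, where $g\in\cS$ is
supported in $4R\leq r\leq5R$. Apply Lemma \ref{adiabatic} to $-g$ with
$\alpha_+=0$, and call the result $\Psi_2$. By (i), it vanishes for
$r\geq5R$. Then
\[
U_\ell^+=\eta(r/R-4)F_\ell+r^{-1/2}e^{i\ell\theta}e^{i\Theta_1}\Psi_2
\]
solves the equation with a negligible error in the region $r\geq R/2$,
$s\leq3D/4$.

For $r\leq2R$, property (ii) gives
$U_\ell^+=r^{-1/2}e^{i\ell\theta}e^{ikr}\alpha(r)$, with $\alpha\la1$ and
$\alpha'\la R^{-1}$. By Green's formula, the flux through a circle in
this region equals the total flux through the $N$ arcs $s=3D/4$, up to a
negligible term. So (\ref{flux}) implies
\begin{equation}
2\pi k|\alpha(r)|^2=1+o(1).
\label{size}
\end{equation}

\emph{Step 3: the tip.} Equation (\ref{bessel}) has the real solution
$\rho^{1/2}J_{\nu\sqrt\mu}(k\rho)$, where $J$ is the Bessel function. By
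(\ref{flux}), the real-linear map
$c\mapsto(\Re(c\mathsf g),\Re(c\mathsf g'))$ is invertible. Hence there
is a unimodular $c$ such that $\Re(c\mathsf g)$ has the same Cauchy data
at $s=D/2$ as a real multiple $\mathsf j$ of this solution. On
$[D/2,3D/4]$, the potential in (\ref{bessel}) is small and monotone, so
the transfer matrices are bounded. Thus $\Re(c\mathsf g)-\mathsf j$ is
negligible there.

Write $A=\nu^2\mu-1/4$. The function
$\mathsf j'^2+(k^2-A\rho^{-2})\mathsf j^2$ vanishes at $\rho=0$, is
$\la1$ at $\rho=D/2$, and has $\rho$--derivative
$2A\rho^{-3}\mathsf j^2$. Consequently,
\begin{equation}
\int_0^{D/2}\mathsf j^2d\rho\la D^3/\nu^2\leq DR\leq D^{3/2}.
\label{tip}
\end{equation}
For $\rho\leq c'\nu$, with $c'$ depending on $K$, we have
$A\rho^{-2}-k^2\geq1$. There $|\mathsf j|$ increases with $\rho$ and
$|\mathsf j|''\geq|\mathsf j|$. In view of (\ref{tip}), $\mathsf j$ is
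negligible for $\nu/L\leq\rho\leq3\nu/L$.

Put
\[
U_\ell(r,\theta)=\tfrac12\bigl(cU_\ell^+(r,\theta)
+\overline{cU_\ell^+(r,-\theta)}\bigr).
\]
This is again an approximate solution, since $W_R$ is real and even. In
the $j$-th guide, for $r\geq 5R$, it equals $e^{i\ell\theta_j}\Re(cG)$.
Using a partition of unity on $[D/2,3D/4]$, continue it by
\[
e^{i\ell\theta_j}(\nu/N)^{1/2}\rho^{-1/2}\,\eta(L\rho/\nu-2)\,
\chi(2\kappa y/L)\,\mathsf j(\rho)\phi(y).
\]
For $s\geq D/2$ the variables separate exactly, so only the cutoffs
produce errors, and these are negligible.

For $r\leq2R$, we have
$U_\ell=r^{-1/2}e^{i\ell\theta}\Re(ce^{ikr}\alpha)$. Let $h_\ell$ be the
exact solution of (\ref{free}) with the same Cauchy data as
$\Re(ce^{ikr}\alpha)$ at $r=R$. The two functions differ by a negligible
term, and we pass from one to the other on $[R,2R]$.

Now (a) and (d) hold by construction, and (b) follows from (\ref{size}).
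The part of $\|U_\ell\|^2_{L^2(r<X)}$ coming from $s\leq3D/4$ is $\la X$.
The rest is present only for $X\geq D/2$ and is bounded by (\ref{tip}).
The gradient is estimated from the equation. This gives (c).
\end{proof}

\begin{lemma}\label{cut}
Fix $M$ and let $R$ be large, $k\in K$, $|t-1|\leq c_0$. Let $\cV$ be a
bounded real potential equal to $tW_R$ for $R^{1/5}\leq r\leq3D$. Suppose
that $v\in H^2(r<3D)$ and that $g=(-\Delta+\cV-k^2)v$ is supported in
$r\leq R^{1/5}$. Then there is $u\in H^2(\mathbb R^2)$, supported in
$r\leq2D$, such that
\[
\|u\|\leq D\|v\|,\qquad \|(-\Delta+\cV-k^2)u-g\|\leq R^{-M}\|v\|.
\]
\end{lemma}

\begin{proof}
For $R^{1/5}\leq r\leq R$, write
$v=r^{-1/2}\sum_{\ell\in\mathbb Z} v_\ell(r)e^{i\ell\theta}$. Each
$v_\ell$ solves (\ref{free}).

If $|\ell|>R^{1/4}$, then
$(|v_\ell|^2)''\geq2|v_\ell|^2+2|v_\ell'|^2$ on $[R^{1/5},3R^{1/5}]$.
Hence the $H^1$ norm of $v_\ell$ on $[2R^{1/5},2R^{1/5}+1]$ is at most
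$C\exp(-cR^{1/5})\|v_\ell\|$, uniformly in $\ell$. Cut all these modes
off on that interval.

If $|\ell|\leq R^{1/4}$, take $U_\ell$ from Lemma \ref{reflect} with
accuracy $M+1$, and let $\zeta=\eta(r-R/2)$. Green's formula for $v$ and
$\zeta\overline{U_\ell}$ gives
\[
2\pi(v_\ell'h_\ell-v_\ell h_\ell')=
-\int\zeta v\,(-\Delta+tW_R-k^2)\overline{U_\ell}\,dx=O(R^{-M-1}\|v\|).
\]
By (b), $v_\ell=c_\ell h_\ell+O(R^{-M-1}\|v\|)$ in $C^1[R/2,R/2+1]$, where
$|c_\ell|\leq C\|v\|$. Using $\zeta$, pass from this mode of $v$ to
$c_\ell U_\ell$. There are $O(R^{1/4})$ such modes, so (a) and (c) give
both estimates.
\end{proof}

To cover all couplings, list the numbers $\pm(1+c_0)^i$, $i\in\mathbb Z$,
in order of increasing $|i|$, starting with position $0$. If $n$ is an
odd multiple of $2^j$, let $t_n$ be the entry in position $j$. Then
$|t_n|\geq1/n$. For every $t\neq0$, the set
\[
\mathcal N_t=\{n:|t/t_n-1|\leq c_0\}
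\]
contains an infinite arithmetic progression. Suppose that $R_1$ is large
and $R_{n+1}\geq D_n^6$, where $D_n=R_n^{1/\delta}$. By Lemma
\ref{geometry},
\begin{equation}
V_0=\sum_{n\geq1}t_n^{-1}W_{R_n}
\label{sum}
\end{equation}
is smooth and $|V_0|\leq\frac12\langle x\rangle^{-\gamma}$.

We will use two known facts about a Schr\"odinger operator $H$ with a
bounded real potential.
\begin{itemize}
\item[(F1)] The spectral measure of $H$ is carried by a Borel set of
energies $E$ for which $H\psi=E\psi$ has a nonzero polynomially bounded
solution \cite[Section C.5]{semi}.
\item[(F2)] If $B\geq0$ is bounded and $Z$ is a Borel set of Lebesgue
measure zero, then $B^{1/2}1_Z(H+\xi B)B^{1/2}=0$ for a.e.
$\xi\in\mathbb R$ \cite[Section 4]{ch}.
\end{itemize}

\medskip
{\it Proof of Theorem \ref{plane}.} Take (\ref{sum}) with
$R_{n+1}=D_n^6$. Fix $t\neq0$, and let $H=-\Delta+tV_0$. Let $H_n$ be the
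Dirichlet restriction of $H$ to the disc $r<3D_n$. Define
\[
Z_t=\bigcap_{A=1}^\infty\bigl\{E>0:\dist(E,\sigma(H_n))<R_n^{-A}
\text{ for infinitely many }n\bigr\}.
\]
Below a fixed energy, $H_n$ has $O(D_n^2)$ eigenvalues. For every
$\epsilon>0$, the series $\sum D_n^2R_n^{-A\epsilon}$ converges if $A$ is
large. Hence $Z_t$ has Hausdorff dimension zero.

Let $E>0$, $E\notin Z_t$. There is $A$ such that
$\|(H_n-E)^{-1}\|\leq R_n^A$ for all large $n$. Let $f\in L^2$ have
compact support, and fix $M>A$. Take an arithmetic progression
$n_1<n_2<\dots$ in $\mathcal N_t$ with $n_1$ large. Then
$R_{n_{i+1}}=R_{n_i}^P$, where $P$ depends only on $t$ and $\delta$.

Start with $g_0=f$. Apply Lemma \ref{cut} to
$v=(H_{n_i}-E)^{-1}g_{i-1}$, with coupling $t/t_{n_i}$. We obtain $u_i$
and $g_i=g_{i-1}-(H-E)u_i$, both supported in
$r\leq2D_{n_i}\leq R_{n_{i+1}}^{1/5}$, such that
\[
\|u_i\|\leq R_{n_i}^{A+1/\delta}\|g_{i-1}\|,\qquad
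\|g_i\|\leq R_{n_i}^{A-M}\|g_{i-1}\|\leq R_{n_i}^{A-M}\|f\|.
\]
Given $n$, choose $M>A+P(A+(n+1)/\delta)$. Then
\begin{equation}
\sum_i\|\langle x\rangle^nu_i\|<\infty,\qquad
\|\langle x\rangle^ng_i\|\to0,\qquad
(H-E)\sum_{i\leq I}u_i=f-g_I .
\label{series}
\end{equation}

Two conclusions follow. First, for each $n$, the equation $(H-E)u=f$ has
a solution with $\langle x\rangle^nu\in L^2$. Second, suppose that
$(H-E)\psi=0$ and $\langle x\rangle^{-n}\psi\in L^2$ for some $n$. Then
(\ref{series}) gives $\langle\psi,f\rangle=\langle\psi,g_I\rangle\to0$
for every such $f$, so $\psi=0$.

Fix a nonzero $B\in C_c^\infty$ with
$0\leq B\leq\frac12\langle x\rangle^{-1}$, and put
$H_{t,\xi}=H+t\xi B$. Let $\psi$ be a polynomially bounded or $L^2$
solution of $H_{t,\xi}\psi=E\psi$, where $E>0$ and $E\notin Z_t$. Solve
$(H-E)u=-t\xi B\psi$ by the first conclusion. The second one gives
$\psi=u$. Thus $\langle x\rangle^n\psi\in L^2$ for all $n$.

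By (F1), the spectral measure of $H_{t,\xi}$ on $(0,\infty)$ is therefore
carried by $Z_t$ and countably many eigenvalues. The negative spectrum is
discrete, since the potential tends to zero. This proves (a) for
$V=V_0+\xi B$ with any $\xi\in[0,1]$. It also proves the conclusion of
(b) whenever $1_{Z_t}(H_{t,\xi})=0$.

The set $Z_t$ does not depend on $\xi$. By (F2), for a.e. $\xi$, every
function in the range of $1_{Z_t}(H_{t,\xi})$ vanishes on $\{B>0\}$. Take
$\psi$ in this range with bounded spectral support. The function
\[
F(x,x_3)=\bigl(\cosh(x_3H_{t,\xi}^{1/2})\psi\bigr)(x)
\]
solves $-\Delta F+t(V_0+\xi B)F=0$ in $\mathbb R^3$ and vanishes on an
open set. By unique continuation, $\psi=0$. So, for each $t\neq0$, we
have $1_{Z_t}(H_{t,\xi})=0$ for a.e. $\xi$.

The set $\{(t,E):E\in Z_t\}$ is Borel, and the spectral measures are
weakly continuous in $(t,\xi)$. Hence the set of pairs for which
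$1_{Z_t}(H_{t,\xi})=0$ is Borel. By Fubini, there is $\xi\in[0,1]$ for
which this equality holds for a.e. $t$. Take $V=V_0+\xi B$. \hfill$\Box$

\medskip
{\bf Remark.} As in \cite{by}, one can form tensor sums. Let $d$ be even,
and add $d/2$ copies of our $V$ in separate pairs of variables. The
resulting $H(t)$ has pure point spectrum for generic $t$. Integrating
first over the variables on which a given copy does not depend, we see
that (\ref{l2}) holds for $\sigma<2\gamma-1$. So, in even dimensions,
generic localization is compatible with (\ref{l2}) for every $\sigma<1$.

\section{Schr\"odinger operators in higher dimensions}

Let $d\geq3$. We write $x=(r\cos\theta,\ r\sin\theta\cdot\hat x)$, where
$\theta\in[0,\pi]$ and $\hat x\in S^{d-2}$. A potential is called
\emph{axial} if it depends only on $r$ and $\theta$. Since $W_R$ is
smooth and even in $x_2$, the function $W_R(r,\theta)$ is a smooth axial
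potential on $\mathbb R^d$.

\begin{theorem}\label{space}
For every $d\geq3$ and $\gamma\in(0,1)$, there is a real axial
$V\in C^\infty(\mathbb R^d)$ with $|V(x)|\leq\langle x\rangle^{-\gamma}$
such that $\sigma_{ac}(H(t))=\emptyset$ for every $t\neq0$.
\end{theorem}

The rotated mirror may leak near the axis, so the previous argument does
not apply. We will estimate the flux through it instead.

Let $Y$ be a normalized spherical harmonic of degree $n_Y$ on $S^{d-2}$.
The space $\mathcal H_Y$ of functions
\[
r^{-(d-1)/2}(\sin\theta)^{-(d-2)/2}\,Y(\hat x)\,u(r,\theta),\qquad
u\in L^2(dr\,d\theta),
\]
reduces $H=-\Delta+\cV$ for every axial $\cV$. We identify such a
function with $u$. Then
\[
H=-\partial_r^2+r^{-2}\cB+\cV,\qquad
\cB=-\partial_\theta^2-\frac14+\frac{c_Y}{\sin^2\theta},\qquad
c_Y=\Bigl(n_Y+\frac{d-3}2\Bigr)^2-\frac14 .
\]
Apart from the term with $c_Y$, this is the planar expression conjugated
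by $r^{1/2}$. The eigenvalues of $\cB$ are
\[
\lambda_l=(l+n_Y+d/2-1)^2-1/4\geq l^2,\qquad l=0,1,\dots
\]
They are simple, with real normalized eigenfunctions $e_l$. Write
$u=\sum u_l(r)e_l(\theta)$. For a bounded interval $J$ and $n\geq1$, put
\[
\|u\|_{J,n}^2=\sum_l(1+l^2/n^2)^{-1}\|u_l\|_{L^2(J)}^2 .
\]
If $g$ is supported in $J\times\Gamma$, where $\Gamma$ is a fixed compact
subset of $(0,\pi)$, then
\begin{equation}
\Bigl|\int ug\,dr\,d\theta\Bigr|\leq
C\|u\|_{J,n}\bigl(\|g\|+n^{-1}\|\partial_\theta g\|\bigr).
\label{dual}
\end{equation}

We need the following weak-type estimate \cite[Lemma 3.1]{aenss}. If $H$
is self-adjoint and $A_1,A_2$ are Hilbert--Schmidt, then
$A_1(H-E-i0)^{-1}A_2$ exists in the Hilbert--Schmidt norm for a.e. $E$,
and
\begin{equation}
\bigl|\{E:\|A_1(H-E-i0)^{-1}A_2\|_{HS}>X\}\bigr|\leq
C\|A_1\|_{HS}\|A_2\|_{HS}/X
\label{weak}
\end{equation}
with an absolute constant $C$.

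\begin{lemma}\label{apriori}
Let $\cV$ be real and axial with $|\cV|\leq C_0$. Let $f\in\mathcal H_Y$
be a unit vector, and let $I$ be a bounded interval. For a.e. $E$, the
limit $u=(H-E-i0)^{-1}f$ exists in $H^2_{\rm loc}(\mathbb R^d)$, and
\[
\bigl|\{E\in I:\|u\|_{J,n}>X\sqrt{n|J|}\}\bigr|\leq C(C_0,I)/X .
\]
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}
(H-z)^{-1}=(H+i)^{-1}+(z+i)(H+i)^{-1}(H-z)^{-1}.
\label{hilbert}
\end{equation}
For every ball $\Omega$, the operator $1_\Omega(H+i)^{-d}$ is
Hilbert--Schmidt \cite[Section B.9]{semi}. Iterating (\ref{hilbert}), we
get the limit in $L^2_{\rm loc}$, and hence in $H^2_{\rm loc}$.

Let $A$ be the operator on $\mathcal H_Y$ that multiplies $u_l$ by
$(1+l^2/n^2)^{-1/2}1_J$. Since $\lambda_l\geq0$, comparison with the
Dirichlet Laplacian on the half-line gives
\[
\|1_J(-\partial_r^2+\lambda_lr^{-2}+1)^{-1}\|_{HS}^2\leq
\operatorname{tr}\,1_J(-\partial_r^2+1)^{-1}1_J\leq|J|/2 .
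\]
Summing in $l$, we get $\|A(H+i)^{-1}\|_{HS}\leq C\sqrt{n|J|}$. Now apply
(\ref{hilbert}) and (\ref{weak}), with $A_2$ the projection onto $f$.
\end{proof}

\begin{lemma}\label{leak}
Fix $Y$, $C_0$, $r_1\geq1$, $\epsilon>0$, and a compact interval
$I\subset(0,\infty)$. The following holds for all large $R$. Let $\cV$ be
real and axial, with $|\cV|\leq C_0$ and $\cV=tW_R$ for
$r_1\leq r\leq3D$, where $|t-1|\leq c_0$. Let $f\in\mathcal H_Y$ be a unit
vector supported in $r\leq r_1$. Then
\[
|\{E\in I:\sigma_f'(E)>\epsilon\}|\leq\epsilon .
\]
\end{lemma}

\begin{proof}
Let $u$ be as in Lemma \ref{apriori}, and $E=k^2$. Constants below do not
depend on $R,\cV,t,f$. Put $J_0=[R/2,R/2+1]$. By Lemma \ref{apriori},
outside a set of energies of measure at most $\epsilon$ we have
\begin{gather}
\|u\|_{[r_1,2r_1],1}+\|u\|_{J_0,1}\leq C_1,\label{good1}\\
\|u\|_{[R/2,6R],\beta R}\leq L\beta^{1/2}R,\qquad
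\|u\|_{[X,2X],X}\leq LX\label{good2}
\end{gather}
for all $X=6R\cdot2^i\leq2D$, $i\geq0$. Indeed, (\ref{good2}) fails on a
set of measure $O(L^{-1}\ln D)=o(1)$. Fix an energy for which these
bounds hold.

By Green's formula,
\[
\pi\sigma_f'(E)=\sum_lF_l,\qquad F_l=\Im(\bar u_lu_l').
\]
Here $F_l$ is constant on $[r_1,R]$, where $u_l''=(\lambda_lr^{-2}-E)u_l$.
For large $l$, this equation gives
$|F_l|\leq Ce^{-cl}\|u_l\|^2_{L^2(r_1,2r_1)}$. By (\ref{good1}), we can
fix $l_1$ such that $\sum_{l>l_1}|F_l|\leq\epsilon$. For $l\leq l_1$, we
have $|u_l|+|u_l'|\leq C_2$ on $[r_1,R]$, because $\lambda_lr^{-2}$ is
integrable. It remains to make each of these finitely many $F_l$ small.

Take $U_0$ and $h=h_0$ from Lemma \ref{reflect} with $M=2/\delta$, and
put $\mathcal W=u_l'h-u_lh'$. The identity
\[
(h^2+h'^2)F_l=\Im\bigl(\overline{(u_lh+u_l'h')}\,\mathcal W\bigr)
\]
shows that $|F_l|\leq CC_2|\mathcal W(R/2)|$. Also
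$\mathcal W'=O(R^{-2})$ on $J_0$.

Let $\epsilon_1>0$. The poles have zero capacity in $S^{d-1}$. Hence
there is a real $\psi\in C_c^\infty(0,\pi)$ with
$\|(1+\cB)^{1/2}(\psi-e_l)\|\leq\epsilon_1$. For
$|\theta-\theta_j|\leq\pi/N$, put
\[
\tilde\psi=\psi(\theta)+\eta(r/R-5)\bigl(\psi(\theta_j)-\psi(\theta)\bigr),
\qquad \Phi=\tilde\psi\,r^{1/2}U_0,\qquad g=(H-E)\Phi .
\]
By (d) of Lemma \ref{reflect}, $\Phi$ is smooth. Its angular support lies
in a fixed compact subset of $(0,\pi)$. Test the equation for $u$ against
$\zeta\Phi$, where $\zeta=\eta(r-R/2)$:
\[
\int\zeta ug\,dr\,d\theta=\int u\,\psi\,(2\zeta'h'+\zeta''h)\,dr\,d\theta .
\]
By (\ref{good1}), replacing $\psi$ by $e_l$ changes the right-hand side
by at most $CC_1\epsilon_1$. After this replacement, it equals
$-\int\zeta'\mathcal W\,dr$. Thus
\begin{equation}
|\mathcal W(R/2)|\leq CC_1\epsilon_1+O(R^{-2})+
\Bigl|\int\zeta ug\,dr\,d\theta\Bigr| .
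\label{wronskian}
\end{equation}

The function $g$ is the sum of three terms. They are the error from (a)
of Lemma \ref{reflect} multiplied by $\tilde\psi r^{1/2}$, the term
$c_Y(r\sin\theta)^{-2}\Phi$, and the commutator
$[-\partial_r^2-r^{-2}\partial_\theta^2,\tilde\psi]\,r^{1/2}U_0$. By
(\ref{dual}) and (\ref{good2}), the first term contributes
$\la DR^{-M}=D^{-1}$ to the integral.

For $r\leq6R$, we use (d) and the bounds
$\partial_\theta^j\tilde\psi=O(1)$ and
$\partial_r\tilde\psi=O((NR)^{-1})\la\beta/R$. They show that the other
two terms are $\la\beta/R$ pointwise. The same is true after applying
$(\beta R)^{-1}\partial_\theta$. By (\ref{dual}) and (\ref{good2}), their
contribution is
\[
\la\beta^{1/2}R\cdot\beta R^{-1/2}=\Lambda^{3/4}R^{-1/4}.
\]
For $r\geq6R$, the commutator vanishes. By (c), the second term
contributes $\la X\cdot X^{-2}X^{3/4}=X^{-1/4}$ on $[X,2X]$.

So the integral in (\ref{wronskian}) tends to zero as $R\to\infty$.
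Choosing first $\epsilon_1$ small and then $R$ large, we get
$\sum_{l\leq l_1}|F_l|\leq\epsilon$. Hence
$\sigma_f'(E)\leq2\epsilon/\pi$.
\end{proof}

{\it Proof of Theorem \ref{space}.} Let $Y_1,Y_2,\dots$ be an orthonormal
basis of spherical harmonics on $S^{d-2}$. Take $R_1$ large. For
$n\geq2$, choose $R_n\geq D_{n-1}^6$ so large that Lemma \ref{leak}
applies to $Y_1,\dots,Y_n$ with
\[
C_0=n,\qquad r_1=3D_{n-1},\qquad \epsilon=1/n,\qquad I=[1/n,n].
\]
Let $V$ be the axial potential given by (\ref{sum}).

Fix $t\neq0$ and a compactly supported unit vector
$f\in\mathcal H_{Y_i}$. For $3D_{n-1}\leq r\leq3D_n$, we have
$tV=(t/t_n)W_{R_n}$. So, for all large $n\in\mathcal N_t$, the spectral
measure of $f$ with respect to $H(t)$ satisfies
\[
|\{E\in[1/n,n]:\sigma_f'(E)>1/n\}|\leq1/n .
\]
Therefore $\sigma_f'=0$ a.e. on $\mathbb R^+$. The negative spectrum is
discrete, and these vectors $f$ span a dense subspace. Hence $H(t)$ has
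no a.c. part. \hfill$\Box$

\medskip
{\bf Remark.} In spherical coordinates, $H(t)$ differs from the
operator-valued model of \cite{den} only by the angular kinetic energy.
In that model, $\|V(r)\|\in L^2$ gives a.c. spectrum for generic $t$. So
the angular term alone is responsible for the failure. Our arguments do
not decide the generic behavior at the endpoint $\gamma=1$. Nor do they
give generic localization with pointwise decay for $d\geq3$.

\section{Appendix: the adiabatic lemma}

We prove Lemma \ref{adiabatic}. The scheme is the usual adiabatic
expansion. The point is that the gain at each step is $\Lambda^{-1}$,
uniformly in $s$.

\medskip
{\it Proof of Lemma \ref{adiabatic}.} For fixed $s$, let
$|v|_j=\sum_{n\leq j}\|e^{\omega\langle y\rangle}\partial_y^nv\|$. From
(A1), (A2), and $v''=(Q-\mu)v-(T-\mu)v$, we obtain
\begin{equation}
|v|_{j+2}\la\kappa^{-1}|(T-\mu)v|_j+|\langle v,\phi\rangle| .
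\label{elliptic}
\end{equation}
In particular, $|\phi|_j\la1$. Write $\mathcal D=s\partial_s$. If
$(T-\mu)v=F$, then
\begin{equation}
(T-\mu)\mathcal D^iv=\mathcal D^iF-\sum_{n=1}^i\binom in
\mathcal D^n(Q-\mu)\,\mathcal D^{i-n}v .
\label{leibniz}
\end{equation}

Suppose that $|\mathcal D^n\phi|_j\la1$ for all $n<i$ and all $j$. Since
$\mathcal D\mu=\langle(\mathcal DQ)\phi,\phi\rangle$, we have
$\mathcal D^n\mu\la\kappa$ for $1\leq n\leq i$. Differentiating
$\|\phi\|^2=1$ gives $\langle\mathcal D^i\phi,\phi\rangle\la1$. Then
(\ref{elliptic}) and (\ref{leibniz}), with $v=\phi$ and $F=0$, give
$|\mathcal D^i\phi|_j\la1$. By induction, $\phi\in\cS$ and
$\mathcal D^i\mu\la\kappa$ for all $i\geq1$.

The same induction, using the derivatives of $\langle v,\phi\rangle=0$,
proves that
\begin{equation}
v\perp\phi,\quad |\mathcal D^i\bigl((T-\mu)v\bigr)|_j\la\kappa\
\text{ for all }i,j\qquad\Longrightarrow\qquad v\in\cS .
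\label{inverse}
\end{equation}

Next, since $p^2-k^2=-b^2\mu$,
\[
e^{-i\Theta}\mathcal L(e^{i\Theta}\Psi)=b^2(T-\mu)\Psi
-i(2p\partial_s+p')\Psi-\partial_s^2\Psi+\cE\Psi .
\]
Take $\Psi=\alpha(s)\phi+v$, where $v\perp\phi$ and
\begin{gather*}
-i(2p\alpha'+p'\alpha)=s^{-1}\langle g,\phi\rangle,\qquad
\alpha(s_+)=\alpha_+,\\
b^2(T-\mu)v=s^{-1}\bigl(g-\langle g,\phi\rangle\phi\bigr)
+2ip\alpha\,\partial_s\phi .
\end{gather*}
The first equation says that
$(p^{1/2}\alpha)'=i(2sp^{1/2})^{-1}\langle g,\phi\rangle$. Since
$p\asymp1$ and $\int ds/s\leq\ln D\la1$, we get $\mathcal D^i\alpha\la1$.
The right-hand side of the second equation is orthogonal to $\phi$ and
belongs to $s^{-1}\cS$. Moreover, $(\beta^2s)^{-1}\leq C\kappa/\Lambda$,
because $s\kappa\geq cR$. So (\ref{inverse}) gives $v\in\Lambda^{-1}\cS$.
By (A3),
\[
e^{-i\Theta}\mathcal L(e^{i\Theta}\Psi)-s^{-1}g=
-i(2p\partial_s+p')v-\partial_s^2\Psi+\cE\Psi\in(\Lambda s)^{-1}\cS .
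\]

Repeat the construction to cancel this remainder, now with $\alpha_+=0$.
Each repetition gains a factor $\Lambda^{-1}=R^{-\delta}$, so finitely
many steps give the accuracy $R^{-M}$. At each step, $\alpha$ is obtained
by integrating from $s_+$, and $v(s)$ depends only on the data at $s$.
This gives (i). Under the assumptions of (ii), every $v$ vanishes on the
interval in question, and every remainder is a multiple of $\phi$ there.
Finally, each step preserves parity, which gives (iii). \hfill$\Box$

\end{document}
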